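\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=0.9in,height=8.6in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\oU}{\overline{U}}
\newcommand{\uU}{\underline{U}}
\newcommand{\oP}{\overline{\Pi}}
\newcommand{\lev}{L\'evy }
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf Regularization by noise on the real line:\\[2pt] exact criteria for a general L\'evy process}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

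\begin{abstract}
We study the equation $\diff U_t=b(U_t)\diff t+\diff X_t$, where $X$ is a real \lev process with characteristic exponent $\Psi$, and determine which processes $X$ restore uniqueness. The equation is well posed for every bounded continuous $b$ if and only if $\liminf_{\xi\to\infty}|\Psi(\xi)-ic\xi|/\xi>0$ for every real $c$. It is well posed for every bounded $b$ of locally bounded variation if and only if $X$ has paths of unbounded variation. When these conditions hold, the solution is unique path by path. When they fail, even uniqueness in law fails for some drift in the class. For these two classes of drifts, this completes the study begun by Tanaka, Tsuchiya and Watanabe \cite{TTW}.

\noindent{\small\textbf{MSC codes}: 60G51, 60H10, 60H50, 34A12}
\end{abstract}

\section{Introduction}

An ordinary differential equation whose right-hand side is not Lipschitz may have many solutions, and adding a random perturbation often leaves only one. For Brownian motion this effect is well understood. Zvonkin \cite{Zvo} showed that every bounded Borel drift gives a unique strong solution, and Davie \cite{Dav} showed that uniqueness holds for almost every individual path of the noise. For noises with jumps the effect depends on the noise, and may be absent.

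In this paper, we consider the equation
\[
U_t=x+X_t+\int_0^t b(U_s)\,\diff s,\qquad t\ge0,
\]
on the real line, and ask for which \lev processes $X$ it has a unique solution for all drifts $b$ in a given class. The problem goes back to Tanaka, Tsuchiya and Watanabe \cite{TTW}. For a symmetric $\alpha$-stable process, they proved uniqueness for bounded Borel drifts when $\alpha>1$ and for bounded continuous drifts when $\alpha=1$. For $\alpha<1$ they gave a H\"older continuous counterexample. Their positive results also cover other processes for which the real part of the characteristic exponent grows fast enough.

A large literature has followed. H\"older drifts, also in higher dimensions, are treated in \cite{CSZ,CZZ,Kul,Pri12}, distributional drifts in \cite{ABM}, and path-by-path uniqueness in \cite{Pri18}. Flows with a drift of bounded variation and a stable noise of index $\alpha>1$ are studied in \cite{AP}. These works assume that the noise smooths at a definite rate, through a comparison with a stable process or a gradient estimate for the semigroup. They give sufficient conditions, whose sharpness is tested within the stable family.

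Discontinuous drifts also arise in risk theory and stochastic control. A drift with one downward step gives the refracted \lev process of Kyprianou and Loeffen \cite{KL}, and monotone drifts give the level-dependent processes of \cite{CPRY}. Both papers deal with spectrally negative noise. For two-sided jumps, Noba \cite{Nob} and Noba, P\'erez and Yamazaki \cite{NPY} take well-posedness as an assumption and list cases in which it holds. Downward steps bring two solutions closer together. Upward steps push them apart, and are the real obstacle to uniqueness.

However, to the best of our knowledge, no necessary and sufficient condition on $X$ has been known, either for continuous drifts or for drifts of bounded variation. We give one for each class, with no a priori assumption on $X$. Let $\Psi$ be the characteristic exponent of $X$.
\begin{enumerate}
\item All bounded continuous drifts give a well-posed equation if and only if
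\[
\liminf_{\xi\to\infty}\frac{|\Psi(\xi)-ic\xi|}{\xi}>0\quad\text{for every }c\in\R
\]
(Theorem \ref{thm_cont}). Otherwise there is a continuous drift for which uniqueness in law fails from every starting point.
\item All bounded drifts of locally bounded variation give a well-posed equation if and only if $X$ has paths of unbounded variation (Theorem \ref{thm_bv}).
\end{enumerate}
We also obtain a sufficient integral test for drifts of finite $p$-variation (Theorem \ref{thm_p}). The criteria show that smoothing is neither necessary nor sufficient for uniqueness. Some processes without densities regularize all continuous drifts, while some with smooth densities and unbounded variation do not. The property can even be lost by adding an independent noise (Remark \ref{rem_ex}). We do not give a criterion for the class of all bounded Borel drifts.

One ingredient of our approach is motivated by the computation of the slope of the value function in \cite[Section 5]{NPY}. That computation rests on three observations. The gap between two refracted paths changes only while they straddle the threshold. These changes have one sign, so their total is bounded. They are weighted by a function that vanishes at the threshold, so they leave no trace in the slope. We regard a drift of bounded variation as a mixture of thresholds and use the first observation; the other two have loose analogues in Section \ref{sec_key}. There we obtain a sign by approximating the drift from one side, and we pair the solution with a dual solution. The outcome is the key estimate of the paper, Theorem \ref{thm_key}, which bounds the amount of straddling in terms of the tail of the \lev measure. It allows us to identify the expected cost of every solution with a single function, and uniqueness follows.

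Several other ideas are borrowed. The duality is that of Siegmund \cite{Sie}. The error term is a commutator in the sense of DiPerna and Lions \cite{DL}, and choosing the mollifier to suit a field of bounded variation is familiar from Ambrosio \cite{Amb}. Integrating a Tanaka-type bound against the variation of a coefficient goes back to Le Gall \cite{LG}. The $L^2$ estimate in Lemma \ref{lem_L2} is of the classical kind used in \cite{Kur,TTW}; what duality adds is the passage from almost every starting point to every starting point. The counterexample combines non-uniqueness for scalar autonomous equations (see \cite{Bin}), averaging by the harmonic mean \cite{Pic}, and homogenization on infinitely many scales, as used by Nadirashvili \cite{Nad} for diffusions.

The paper proceeds as follows. Section \ref{sec_problem} formulates the problem and Section \ref{sec_ext} constructs the extremal solutions. Section \ref{sec_main} contains the main results. The key estimate is proved in Section \ref{sec_key} and the counterexample is built in Section \ref{sec_counter}.

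\section{The problem}\label{sec_problem}

Let $X=(X_t)_{t\ge0}$ be a real \lev process with $X_0=0$, equipped with the usual augmentation of its natural filtration. We write $\E[e^{i\xi X_t}]=e^{-t\Psi(\xi)}$, where
\[
\Psi(\xi)=-i\gamma\xi+\frac12\sigma^2\xi^2+\int\big(1-e^{i\xi z}+i\xi z1_{\{|z|<1\}}\big)\Pi(\diff z),\qquad \xi\in\R.
\]
For $r>0$, put $\oP_+(r):=\Pi((r,\infty))$ and $\oP(r):=\Pi(\{|z|>r\})$. We have $\mathrm{Re}\,\Psi\ge0$ and $\Psi(-\xi)=\overline{\Psi(\xi)}$, and the function $\sqrt{|\Psi|}$ is subadditive \cite[Section 7]{BF}.

The paths of $X$ have bounded variation exactly when $\sigma=0$ and $\int_0^1\oP(r)\diff r<\infty$. In that case $X_t=\delta t+\sum_{s\le t}\Delta X_s$ for a constant $\delta$, and
\begin{equation}\label{bv_facts}
\lim_{\xi\to\infty}\frac{\Psi(\xi)}{\xi}=-i\delta,\qquad \lim_{t\downarrow0}\frac{X_t}{t}=\delta\quad\text{a.s.};
\end{equation}
see \cite[Proposition I.2]{Ber} and \cite[Theorem 43.20]{Sat}.

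By a \emph{drift} we mean a bounded function $b:\R\to\R$ with at most countably many discontinuities. This covers bounded functions that are continuous or have locally finite $p$-variation. Given an interval $I$, we call $b$ a \emph{drift in $I$} if $[\inf b,\sup b]\subset I$. Our equation is
\begin{equation}\label{sde}
U_t=x+X_t+\int_0^tb(U_s)\,\diff s,\qquad t\ge0.
\end{equation}
It makes sense for each fixed path of $X$. We say that \eqref{sde} is \emph{well posed} if, for every $x\in\R$, there is an adapted process $U$ such that, for almost every path of $X$, the path of $U$ is the one and only c\`adl\`ag solution. This implies strong existence, pathwise uniqueness and uniqueness in law. The problem is to find all $X$ for which \eqref{sde} is well posed for every drift in a given class.

The answer for continuous drifts involves the function
\begin{equation}\label{ell}
\ell(c):=\liminf_{\xi\to\infty}\frac{|\Psi(\xi)-ic\xi|}{\xi}\in[0,\infty],\qquad c\in\R.
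\end{equation}
Note that $\Psi(\xi)-ic\xi$ is the exponent of $X_t+ct$. If $\sigma>0$, then $\ell\equiv\infty$. If $X$ has bounded variation, then $\ell(c)=|\delta+c|$ by \eqref{bv_facts}.

\begin{remark}\label{rem_sym}
Replacing $(X_t,b)$ by $(X_t+ct,b-c)$ does not change the solutions of \eqref{sde}. Replacing $(x,X,b)$ by $(-x,-X,-b(-\,\cdot))$ changes their sign.
\end{remark}

We shall work with processes of the form
\begin{equation}\label{ito}
U_t=U_0+X_t+\int_0^ta_s\,\diff s,
\end{equation}
where $U_0$ is independent of $X$ and is added to the filtration, and $a$ is bounded and progressively measurable. The \emph{occupation measure} of $U$ is the probability measure $\E\int_0^\infty e^{-t}1_{\{U_t\in\,\cdot\,\}}\diff t$. For $f\in C_b^2(\R)$, let
\[
\cL f(u):=\gamma f'(u)+\frac12\sigma^2f''(u)+\int\big(f(u+z)-f(u)-zf'(u)1_{\{|z|<1\}}\big)\Pi(\diff z).
\]
It\^o's formula gives
\begin{equation}\label{dynkin}
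\E\int_0^\infty e^{-t}\big(f(U_t)-\cL f(U_t)-a_tf'(U_t)\big)\diff t=\E f(U_0).
\end{equation}

\section{Extremal solutions}\label{sec_ext}

In this section, we reduce well-posedness to the equality of two adapted processes. We call the pair $(X,b)$ \emph{transversal} if $X$ has unbounded variation, or if it has bounded variation and $-\delta\notin[\inf b,\sup b]$. For a drift with one step, this is Case 1 of \cite{NPY}. The reason for the definition is the next lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{lem_point}
Let $U$ be as in \eqref{ito}, let $y\in\R$, and put $N:=\{t\ge0:U_t=y\}$.
\begin{enumerate}
\item If $X$ has unbounded variation, then $N$ is a.s.\ Lebesgue null.
\item If $X$ has bounded variation, then a.s.\ $a_t=-\delta$ for almost every $t\in N$.
\end{enumerate}
\end{lemma}

For a drift $b$ and $n\ge1$, set
\[
b^n(u):=\sup_{y}\{b(y)-n|u-y|\},\qquad b_n(u):=\inf_y\{b(y)+n|u-y|\}.
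\]
These functions are $n$-Lipschitz, and $\inf b\le b_n\le b_{n+1}\le b\le b^{n+1}\le b^n\le\sup b$. If $u_n\to u$ and $b$ is continuous at $u$, then $b^n(u_n)$ and $b_n(u_n)$ tend to $b(u)$.

For a Lipschitz drift $\beta$, Picard iteration gives a unique solution $U^{\beta,x}$ of \eqref{sde}. It is adapted, and is jointly measurable in $x$, $t$ and the path of $X$. Suppose that $U$ solves \eqref{sde} on $[0,T]$ with a drift $b\le\beta$ and $U_0\le x$. Then $D:=(U-U^{\beta,x})^+$ is Lipschitz, $D_0=0$ and $D'\le\mathrm{Lip}(\beta)D$ a.e. Hence $U\le U^{\beta,x}$ on $[0,T]$. The same holds with all inequalities reversed. We may therefore define the monotone limits
\[
\oU^x:=\lim_{n\to\infty}U^{b^n,x},\qquad \uU^x:=\lim_{n\to\infty}U^{b_n,x}.
\]
They are non-decreasing in $x$, and every solution $U$ of \eqref{sde} on an interval $[0,T]$, adapted or not, satisfies
\begin{equation}\label{sandwich}
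\uU^x_t\le U_t\le\oU^x_t,\qquad 0\le t\le T.
\end{equation}
We also use these processes with $x$ replaced by a random variable independent of $X$.

\begin{lemma}\label{lem_ext}
Let $U$ be $\oU^x$ or $\uU^x$.
\begin{enumerate}
\item $U$ has the form \eqref{ito} with $a_t\in[\inf b,\sup b]$, and $a_t=b(U_t)$ for almost every $t$ such that $b$ is continuous at $U_t$.
\item If $b$ is continuous, or if $(X,b)$ is transversal, then $U$ solves \eqref{sde} a.s. In the transversal case its occupation measure has no atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $U=\oU^x$; the other case is the same. The difference quotients of $U-X$ lie in $[\inf b,\sup b]$, so $U$ has the form \eqref{ito}. The uniformly bounded functions $t\mapsto b^n(U_t^{b^n,x})$ converge to $a$ weakly in $L^2[0,T]$, because their primitives converge. They converge pointwise to $b(U_t)$ at each $t$ such that $b$ is continuous at $U_t$. This proves (1), and (2) for continuous $b$. In the transversal case, Lemma \ref{lem_point} shows that $U$ spends no time at any given point. Hence it spends no time in the countable set of discontinuities of $b$.
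\end{proof}

Let $\Phi$ be the standard normal distribution function, which serves as a running cost, and put
\[
\overline v(x):=\E\int_0^\infty e^{-t}\Phi(\oU^x_t)\diff t,\qquad \underline v(x):=\E\int_0^\infty e^{-t}\Phi(\uU^x_t)\diff t.
\]

\begin{remark}\label{rem_dich}
The function $\Phi$ is strictly increasing, and $\oU^x-\uU^x$ is continuous and nonnegative. So $\overline v(x)=\underline v(x)$ if and only if $\oU^x=\uU^x$ a.s. Suppose that both processes are solutions. If they agree a.s.\ for every $x$, then \eqref{sde} is well posed by \eqref{sandwich}. If they do not agree for some $x$, then they are two strong solutions with different laws.
\end{remark}

For a compact interval $J=[y_1,y_2]$, let $b_J(u):=b((u\vee y_1)\wedge y_2)$.

\begin{lemma}\label{lem_loc}
Let $(X,b)$ be transversal. Suppose that every point lies in the interior of some $J$ for which the equation with drift $b_J$ is well posed. Then \eqref{sde} is well posed.
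\end{lemma}

\begin{proof}
Choose countably many such $J$ whose interiors cover $\R$. Each pair $(X,b_J)$ is transversal, so its extremal solutions from any fixed point agree a.s. Let $\tau:=\inf\{t:\oU^x_t\ne\uU^x_t\}$. On $\{\tau<\infty\}$ the two processes have a common value $Z$ at time $\tau$, since their difference is continuous. By the strong Markov property of $X$ and Fubini's theorem, a.s.\ on this event and for all the chosen $J$, the extremal solutions for $b_J$ started at $Z$ and driven by $X_{\tau+\cdot}-X_\tau$ agree.

Take $J$ with $Z$ in its interior. By right-continuity, $\oU^x$ and $\uU^x$ stay in $J$ for a positive time after $\tau$, and so they solve the equation for $b_J$ during that time. By \eqref{sandwich} they agree there, which contradicts the definition of $\tau$. Thus $\tau=\infty$ a.s.
\end{proof}

\section{The main results}\label{sec_main}

In Sections \ref{sub_cand}--\ref{sub_ver}, the pair $(X,b)$ is transversal, $U$ is an adapted solution of \eqref{sde} with an initial value $U_0$ independent of $X$, and $m$ is its occupation measure.

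\subsection{Candidate cost function}\label{sub_cand}

The pair $(-X,-b)$ is also transversal. Let $Y$ be its maximal solution, started from a standard normal variable $Y_0$ independent of $X$. Thus
\[
Y_t=Y_0-X_t-\int_0^tb(Y_s)\,\diff s,\qquad t\ge0.
\]
Let $\nu$ be the occupation measure of $Y$. Our candidate for both $\overline v$ and $\underline v$ is the function whose slope is $\nu$:
\[
h(x):=\nu((-\infty,x]),\qquad x\in\R.
\]
It is continuous by Lemma \ref{lem_ext}(2).

A \emph{kernel} is a smooth probability density $\rho$ with compact support in $(0,\infty)$. For bounded $f$, write $f^\rho(u):=\int f(u+r)\rho(r)\diff r$. With $K(y):=\int_{-y}^\infty\rho(r)\diff r$, we have
\[
h^\rho(u)=\int K(u-w)\nu(\diff w),\qquad (h^\rho)'(u)=\int\rho(w-u)\nu(\diff w),\qquad \Phi^\rho(u)=\E K(u-Y_0).
\]
For fixed $u$, the process $u-Y$ has the form \eqref{ito} with $a_t=b(Y_t)$. Apply \eqref{dynkin} to this process and to $K\in C_b^2(\R)$. Writing $\cG f:=\cL f+bf'$, we obtain
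\begin{equation}\label{approx_eq}
h^\rho(u)-\cG h^\rho(u)=\Phi^\rho(u)+\int\big(b(w)-b(u)\big)\rho(w-u)\,\nu(\diff w),\qquad u\in\R.
\end{equation}
If $b$ is a step function with threshold $y$, the last integral involves only pairs $(u,w)$ that straddle $y$.

\subsection{The straddling estimate}

The next theorem controls such pairs, with a bound that depends neither on the threshold nor on the drift. Its proof is given in Section \ref{sec_key}.

\begin{theorem}\label{thm_key}
For every $y\in\R$,
\begin{equation}\label{key}
\iint_{\{u\le y\le w,\ u<w\}}\oP_+(w-u)\,m(\diff u)\,\nu(\diff w)\le1.
\end{equation}
\end{theorem}

\subsection{Verification lemma}\label{sub_ver}

For a kernel $\rho$, define
\[
R(\rho):=\iint|b(w)-b(u)|\,\rho(w-u)\,m(\diff u)\,\nu(\diff w).
\]

\begin{lemma}\label{lem_ver}
Let $\rho_j$ be kernels whose supports shrink to $0$. If $\liminf_jR(\rho_j)=0$, then
\[
\E\int_0^\infty e^{-t}\Phi(U_t)\,\diff t=\E h(U_0).
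\]
\end{lemma}

\begin{proof}
Integrate \eqref{approx_eq} against $m$ and use \eqref{dynkin}. This gives $|\E h^\rho(U_0)-\int\Phi^\rho\diff m|\le R(\rho)$. Since $h$ and $\Phi$ are bounded and continuous, we may pass to the limit along a subsequence on which $R(\rho_j)\to0$.
\end{proof}

\subsection{Well-posedness}

We can now state the two criteria. Let $I$ be a nonempty open interval; the statements in the introduction correspond to $I=\R$.

\begin{theorem}\label{thm_cont}
Equation \eqref{sde} is well posed for every continuous drift in $I$ if and only if $\ell(c)>0$ for all $c\in I$. If this condition fails, there is a continuous drift in $I$ for which \eqref{sde} has two strong solutions with different laws from every starting point.
\end{theorem}

\begin{theorem}\label{thm_bv}
Equation \eqref{sde} is well posed for every drift in $I$ of locally bounded variation if and only if $X$ has unbounded variation, or has bounded variation with $-\delta\notin I$. If this condition fails, there is a monotone drift in $I$ for which \eqref{sde} has two strong solutions with different laws from $x=0$.
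\end{theorem}

The main part of Theorem \ref{thm_bv} is the case $p=1$ of the following result.

\begin{theorem}\label{thm_p}
Let $p\ge1$ and suppose that
\begin{equation}\label{test}
\int_0^1r^{p-1}\,\oP(r)^{(p+1)/2}\,\diff r=\infty.
\end{equation}
Then \eqref{sde} is well posed for every drift of locally finite $p$-variation.
\end{theorem}

\begin{proof}
The integrand in \eqref{test} is $\oP(r)\,(r^2\oP(r))^{(p-1)/2}$, and $r^2\oP(r)$ is bounded on $(0,1)$. So $X$ has unbounded variation, and every pair $(X,b)$ is transversal. By Remark \ref{rem_sym}, we may assume that \eqref{test} holds with $\oP_+$ in place of $\oP$. By Lemma \ref{lem_loc}, we may assume that $b$ has finite $p$-variation on $\R$.

Let $\Lambda(y)$ be the supremum of $\sum_i|b(y_i)-b(y_{i-1})|^p$ over finite increasing sequences in $(-\infty,y]$, and let $\mu$ be the finite Stieltjes measure of $\Lambda$. For $u<w$,
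\[
|b(w)-b(u)|^p\le\Lambda(w)-\Lambda(u)\le\mu([u,w]).
\]
Fix $x$, and let $U$ be $\oU^x$ or $\uU^x$. Integrating \eqref{key} against $\mu(\diff y)$ gives
\begin{equation}\label{mixed}
\iint_{\{u<w\}}|b(w)-b(u)|^p\,\oP_+(w-u)\,m(\diff u)\nu(\diff w)\le\mu(\R).
\end{equation}
Put $r_j:=2^{-j}$ and $P_j:=\oP_+(3r_j)$, and consider only $j$ so large that $P_j>0$. Let $S_j$ be the contribution to the left side of \eqref{mixed} from the strip $D_j:=\{r_j<w-u\le2r_j\}$. The strips are disjoint, so $\sum_jS_j<\infty$.

The strip $D_j$ is covered by the rectangles $A_k\times B_k$, $k\in\mathbb Z$, where $A_k:=((k-1)r_j,kr_j]$ and $B_k:=(kr_j,(k+2)r_j]$. By \eqref{key} with $y=kr_j$, we have $m(A_k)\nu(B_k)\le1/P_j$. The Cauchy--Schwarz inequality then gives
\[
(m\otimes\nu)(D_j)\le P_j^{-1/2}\sum_k\sqrt{m(A_k)\nu(B_k)}\le\sqrt2\,P_j^{-1/2}.
\]
Choose a kernel $\rho_j\le2/r_j$ supported in $(r_j,2r_j)$. By H\"older's inequality,
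\[
R(\rho_j)^p\le\Big(\frac2{r_j}\Big)^p\,\frac{S_j}{P_j}\,\big(\sqrt2\,P_j^{-1/2}\big)^{p-1}=\frac{C_p\,S_j}{r_j^pP_j^{(p+1)/2}},
\]
where $C_p$ depends only on $p$. On the other hand,
\[
\int_{3r_j}^{6r_j}r^{p-1}\oP_+(r)^{(p+1)/2}\diff r\le6^p\,r_j^pP_j^{(p+1)/2},
\]
so $\sum_jr_j^pP_j^{(p+1)/2}=\infty$. Since $\sum_jS_j<\infty$, it follows that $\liminf_jR(\rho_j)=0$. Lemma \ref{lem_ver} gives $\overline v(x)=h(x)=\underline v(x)$, and Remark \ref{rem_dich} completes the proof.
\end{proof}

Two more results are needed for Theorems \ref{thm_cont} and \ref{thm_bv}. The first treats drifts of small oscillation.

\begin{lemma}\label{lem_L2}
If $b$ is a drift with $\sup|b-c|<\ell(c)$ for some $c\in\R$, then \eqref{sde} is well posed.
\end{lemma}

\begin{proof}
By Remark \ref{rem_sym}, we may take $c=0$. Put $\kappa:=\sup|b|$. If $X$ has bounded variation, then $\kappa<\ell(0)=|\delta|$. So $(X,b)$ is transversal in all cases. Fix $\kappa'\in(\kappa,\ell(0))$. Since $\mathrm{Re}\,\Psi\ge0$, we have $|1+\Psi|\ge1\vee|\Psi|$. In particular, there is $\xi_0$ such that $|1+\Psi(\xi)|\ge\kappa'|\xi|$ for $|\xi|\ge\xi_0$.

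Let $U$ be an adapted solution whose initial value has a density $g\in L^2(\R)$. We denote Fourier transforms by hats. Applying \eqref{dynkin} to $f(u)=e^{i\xi u}$, we get
\[
(1+\Psi(\xi))\,\widehat m(\xi)=\widehat g(\xi)+i\xi\,\widehat{bm}(\xi).
\]
Hence $|\widehat m|\le1_{(-\xi_0,\xi_0)}+|\widehat g|+|\widehat{bm}|/\kappa'$. Let $\varphi_\varepsilon$ be the centered normal density with variance $\varepsilon$. Multiply the last inequality by $\widehat{\varphi_\varepsilon}$, and use Plancherel's theorem together with $|(bm)*\varphi_\varepsilon|\le\kappa\,m*\varphi_\varepsilon$. This yields
\[
\|m*\varphi_\varepsilon\|_2\le\sqrt{\xi_0}+\|g\|_2+\frac{\kappa}{\kappa'}\|m*\varphi_\varepsilon\|_2.
\]
The norm on the left is finite, so it is bounded uniformly in $\varepsilon$. Thus $m$ has a density in $L^2(\R)$. The same argument applies to $(-X,-b)$ and shows that $\nu$ has a density in $L^2(\R)$. We denote the densities by the same letters. For a kernel $\rho$ supported in $(0,\varepsilon)$,
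\[
R(\rho)\le\|\nu\|_2\sup_{0<r<\varepsilon}\big\|(b(\cdot+r)-b)\,m\big\|_2.
\]
The right side tends to $0$ with $\varepsilon$ by dominated convergence, since $b$ is continuous almost everywhere. Therefore Lemma \ref{lem_ver} applies to $U$.

Now fix $x$ and $\eta>0$. Take for $U$ the maximal solution with $U_0$ uniform on $[x,x+\eta]$, and then the minimal solution with $U_0$ uniform on $[x-\eta,x]$. As $\overline v$ and $\underline v$ are non-decreasing,
\[
\overline v(x)\le\frac1\eta\int_x^{x+\eta}\overline v=\frac1\eta\int_x^{x+\eta}h,\qquad
\underline v(x)\ge\frac1\eta\int_{x-\eta}^x\underline v=\frac1\eta\int_{x-\eta}^xh.
\]
Since $h$ is continuous, letting $\eta\downarrow0$ gives $\overline v(x)\le h(x)\le\underline v(x)$. We conclude by Remark \ref{rem_dich}.
\end{proof}

The second result is the counterexample, which is proved in Section \ref{sec_counter}.

\begin{proposition}\label{prop_counter}
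Suppose that $\ell(c)=0$, and let $a>0$. There is a continuous function $b:\R\to[c,c+2a]$ such that $\E[\oU^x_1-\uU^x_1]\ge a/2$ for all $x\in\R$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_cont}]
Suppose that $\ell>0$ on $I$, and let $b$ be a continuous drift in $I$. If $X$ has bounded variation, then $\ell(-\delta)=0$, so $-\delta\notin I$. Thus $(X,b)$ is transversal. Given $y\in\R$, put $c:=b(y)$. By continuity, $\sup|b_J-c|<\ell(c)$ for a small interval $J$ centered at $y$. Lemmas \ref{lem_L2} and \ref{lem_loc} show that \eqref{sde} is well posed.

If $\ell(c)=0$ for some $c\in I$, apply Proposition \ref{prop_counter} with $c+2a\in I$. By Lemma \ref{lem_ext}(2) and Remark \ref{rem_dich}, $\oU^x$ and $\uU^x$ are strong solutions with different laws for every $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bv}]
Let $b$ be a drift in $I$ of locally bounded variation. If $\sigma>0$, then $\ell\equiv\infty$ and Lemma \ref{lem_L2} applies. If $\sigma=0$ and $X$ has unbounded variation, then Theorem \ref{thm_p} applies with $p=1$. If $X$ has bounded variation and $-\delta\notin I$, let $c$ be the midpoint of $[\inf b,\sup b]$. Then $\sup|b-c|<|\delta+c|=\ell(c)$, and Lemma \ref{lem_L2} applies again.

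In the remaining case, $X$ has bounded variation and $-\delta\in I$. By Remark \ref{rem_sym}, we may assume that $\delta=0$. Take $a>0$ with $[-a,a]\subset I$, and let $b:=a\,\mathrm{sgn}$, where $\mathrm{sgn}(0)=0$. By Lemmas \ref{lem_ext}(1) and \ref{lem_point}(2), both $\oU^0$ and $\uU^0$ solve \eqref{sde}. By \eqref{bv_facts}, a.s.\ $X_t-at<0<X_t+at$ on some interval $(0,T]$. So both functions $X_t\pm at$ solve \eqref{sde} on $[0,T]$, and \eqref{sandwich} gives $\oU^0\ne\uU^0$. Their laws differ by Remark \ref{rem_dich}.
\end{proof}

\begin{remark}\label{rem_ex}
We illustrate the criteria with $I=\R$.
\begin{enumerate}
\item For a symmetric $\alpha$-stable process, both criteria reduce to $\alpha\ge1$, in agreement with \cite{TTW}.

\item Let $\gamma=\sigma=0$ and $\Pi(\diff z)=1_{\{|z|<1/2\}}\diff z/(z^2\log(1/|z|))$. Then $X$ has unbounded variation. Moreover, $\Psi(\xi)$ is of order $\xi/\log\xi$, so $X_t$ has a smooth density and $\ell(0)=0$. This noise regularizes all drifts of locally bounded variation, but not all continuous drifts.

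\item Suppose that exactly one of $\int_{(0,1)}z\,\Pi(\diff z)$ and $\int_{(-1,0)}|z|\,\Pi(\diff z)$ is infinite. We have
\[
\frac{\mathrm{Im}\,\Psi(\xi)}{\xi}=-\gamma+\int\Big(z1_{\{|z|<1\}}-\frac{\sin\xi z}{\xi}\Big)\Pi(\diff z).
\]
For $|z|<1$, the integrand has the sign of $z$, is at most $2|z|$ in modulus, and tends to $z$. Fatou's lemma on one half-line and dominated convergence on the other give $\ell\equiv\infty$. By Lemma \ref{lem_L2}, equation \eqref{sde} is well posed for every drift.

\item Let $\alpha\in[1,2)$, $z_k:=2^{-k!}$, $\sigma=0$ and $\Pi:=\sum_kz_k^{-\alpha}\epsilon_{z_k}$, where $\epsilon_z$ is the unit mass at $z$. For $\xi_k:=2\pi/z_k$,
\[
\mathrm{Re}\,\Psi(\xi_k)\le\frac{\xi_k^2}2\sum_{j>k}z_j^{2-\alpha}\longrightarrow0.
\]
So $X_t$ has no density, by the Riemann--Lebesgue lemma. Let $X'$ be an independent copy of $X$. By (3), each of $X$ and $-X'$ regularizes all continuous drifts. Their sum has exponent $2\,\mathrm{Re}\,\Psi$, and by Theorem \ref{thm_cont} it does not.
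\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{thm_key}}\label{sec_key}

We first replace $h$ by a smooth function that satisfies a one-sided version of \eqref{approx_eq}. We then cut this function off at the threshold.

\subsection{Approximation from one side}

Let $Y^n$ solve
\[
Y^n_t=Y_0-X_t-\int_0^tb_n(Y_s^n)\,\diff s.
\]
Let $\nu_n$ be its occupation measure and $h_n$ the distribution function of $\nu_n$. The pair $(-X,-b_n)$ is transversal, so $h_n$ is continuous, and hence uniformly continuous. Since $-b_n=(-b)^n$, we have $Y^n\downarrow Y$. Thus $\nu_n\to\nu$ weakly, and $h_n\to h$ pointwise because $h$ is continuous.

Fix a kernel $\rho_1$ supported in $(0,1)$. For $\varepsilon>0$, put $\rho(r):=\varepsilon^{-1}\rho_1(r/\varepsilon)$ and $g:=h_n^\rho$. Then $g\in C_b^2(\R)$, $0\le g\le1$ and $g'\ge0$. Identity \eqref{approx_eq} for the drift $b_n$ reads
\[
g(u)-\cL g(u)-b_n(u)g'(u)=\Phi^\rho(u)+\int\big(b_n(w)-b_n(u)\big)\rho(w-u)\,\nu_n(\diff w).
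\]
Since $b_n$ is $n$-Lipschitz, the last integral is at most
\[
\eta_{n,\varepsilon}:=n\,\|\rho_1\|_\infty\sup_u\big(h_n(u+\varepsilon)-h_n(u)\big),
\]
which tends to $0$ as $\varepsilon\downarrow0$ for fixed $n$. Replacing $b_n$ by $b$ on the left subtracts the term $(b-b_n)g'$. We need no bound on the size of this term, because it is nonnegative. Therefore
\begin{equation}\label{onesided}
g-\cG g\le1+\eta_{n,\varepsilon}\qquad\text{on }\R.
\end{equation}

\subsection{A weight that vanishes at the threshold}

Fix $y\in\R$. Let $\phi\in C^2(\R)$ be convex, with $\phi=0$ on $(-\infty,g(y)]$ and $0\le\phi'\le1$. Then $\phi\circ g\in C_b^2(\R)$, and
\[
\cG(\phi\circ g)=\phi'(g)\,\cG g+\Gamma,
\]
where
\begin{align*}
\Gamma(u):={}&\frac12\sigma^2\phi''(g(u))\,g'(u)^2\\
&+\int\Big[\phi(g(u+z))-\phi(g(u))-\phi'(g(u))\big(g(u+z)-g(u)\big)\Big]\Pi(\diff z).
\end{align*}
By convexity, $\Gamma\ge0$. Since $\phi(0)=0$, convexity also gives $\phi(g)\le g\,\phi'(g)$. We apply \eqref{dynkin} to $U$ and $\phi\circ g$, and then use \eqref{onesided}:
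\begin{align*}
0\le\E\,\phi(g(U_0))&=\int\big(\phi(g)-\phi'(g)\cG g-\Gamma\big)\diff m\\
&\le\int\phi'(g)\,(g-\cG g)\,\diff m-\int\Gamma\,\diff m\le1+\eta_{n,\varepsilon}-\int\Gamma\,\diff m.
\end{align*}
For $u\le y$, we have $g(u)\le g(y)$, and so $\phi(g(u))=\phi'(g(u))=0$. Consequently,
\[
\int_{(-\infty,y]}m(\diff u)\int\phi(g(u+z))\,\Pi(\diff z)\le\int\Gamma\,\diff m\le1+\eta_{n,\varepsilon}.
\]
Let $\phi$ tend pointwise to $(\,\cdot-g(y))^+$, then let $\varepsilon\downarrow0$, and finally let $n\to\infty$. Fatou's lemma, used at each step, gives
\[
\int_{(-\infty,y]}m(\diff u)\int\big(h(u+z)-h(y)\big)^+\,\Pi(\diff z)\le1.
\]
As $\nu$ has no atoms, $(h(u+z)-h(y))^+=\nu(\{w:y\le w<u+z\})$. Integrating first with respect to $z$ gives \eqref{key}. \qed

\section{Proof of Proposition \ref{prop_counter}}\label{sec_counter}

By Remark \ref{rem_sym}, we may take $c=0$. Fix $\xi_j\to\infty$ with $\Psi(\xi_j)/\xi_j\to0$. We first show that suitable oscillations at the frequencies $\xi_j$ can be added to a drift with almost no effect on the solution. We then use such oscillations to bring two drifts together while their solutions stay apart.

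\subsection{Oscillations that do not move the solution}

Let $\psi(y):=2(\cos y)^+$. Put $H(0):=0$ and
\[
H(s):=\Big(\frac1{2\pi}\int_0^{2\pi}\frac{\diff y}{\psi(y)\vee s}\Big)^{-1},\qquad s>0.
\]
Since $\psi$ vanishes on half of each period, $s\le H(s)\le2s$. Also $H(1)>1$, and $H(s)=s$ for $s\ge2$. The function $H$ is locally Lipschitz on $(0,\infty)$, and for almost every $s$,
\[
H'(s)=\frac{H(s)^2}{s^2}\cdot\frac{|\{y\in[0,2\pi]:\psi(y)<s\}|}{2\pi}\ge\frac12.
\]
So $H$ has an increasing, $2$-Lipschitz inverse on $[0,\infty)$, and $\theta:=H^{-1}(1)\in(0,1)$. For $a>0$, define
\[
T_a(l,y):=a\,\big(\psi(y)\vee H^{-1}(l/a)\big),\qquad l\ge0,\ y\in\R.
\]
The following properties are immediate.
\begin{enumerate}
\item[(a)] $T_a$ is Lipschitz, it is $2$-Lipschitz in $l$, and $T_a(l,y)\ge l/2$.
\item[(b)] $T_a(l,y)=l$ for $l\ge2a$, and $T_a(l,y)\in[0,2a]$ for $l\le2a$.
\item[(c)] For $l>0$, the mean of $l/T_a(l,\cdot)$ over a period is $1$.
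\item[(d)] $T_a(l\vee a,y)=T_a(l,y)\vee\theta a$.
\end{enumerate}

A function is \emph{almost periodic} if it is a uniform limit of linear combinations of the functions $u\mapsto e^{i\eta u}$, $\eta\in\R$. By the Weierstrass theorem, a continuous function of finitely many almost periodic functions is almost periodic. Let $\mathcal B$ be the set of nonnegative, Lipschitz, almost periodic functions.

\begin{lemma}\label{lem_hom}
Let $a>0$ and $\beta\in\mathcal B$, and put $B_j(u):=T_a(\beta(u),\xi_ju)$. Then $B_j\in\mathcal B$, and
\[
\lim_{j\to\infty}\ \sup_{x\in\R}\ \E\big|U_1^{B_j,x}-U_1^{\beta,x}\big|=0.
\]
\end{lemma}

\begin{proof}
It is clear that $B_j\in\mathcal B$, and by (b) these functions are uniformly bounded. Write $V:=U^{B_j,x}$. For $\zeta\ne0$, It\^o's formula shows that
\[
M_t:=e^{i\zeta V_t}-e^{i\zeta x}-\int_0^t\big(i\zeta B_j(V_s)-\Psi(\zeta)\big)e^{i\zeta V_s}\diff s
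\]
is a martingale with $\E|M_t|^2=t\big(\sigma^2\zeta^2+\int|e^{i\zeta z}-1|^2\Pi(\diff z)\big)=2t\,\mathrm{Re}\,\Psi(\zeta)$. Hence, for $t\le1$,
\begin{equation}\label{osc}
\E\Big|\int_0^te^{i\zeta V_s}B_j(V_s)\,\diff s\Big|\le\frac{2+|\Psi(\zeta)|+\sqrt{2|\Psi(\zeta)|}}{|\zeta|}.
\end{equation}
Take $\zeta=\eta+k\xi_j$, where $\eta\in\R$ and $k\in\mathbb Z\setminus\{0\}$ are fixed. By subadditivity,
\[
\sqrt{|\Psi(\zeta)|}\le\sqrt{|\Psi(\eta)|}+|k|\sqrt{|\Psi(\xi_j)|},
\]
so the right side of \eqref{osc} tends to $0$ as $j\to\infty$.

Fix $\varepsilon>0$ and let
\[
Q(l,y):=1-\frac{l+\varepsilon}{T_a(l+\varepsilon,y)},\qquad 0\le l\le\sup\beta,\quad y\in\R.
\]
This function is continuous, and it is periodic in $y$ with mean zero by (c). By Fej\'er's theorem it is a uniform limit of finite sums $\sum_{k\ne0}c_k(l)e^{iky}$ with continuous $c_k$. Each $c_k\circ\beta$ is almost periodic. So $Q(\beta(u),y)$ is a uniform limit of linear combinations of the functions $e^{i\eta u}e^{iky}$ with $k\ne0$. Therefore \eqref{osc} gives
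\begin{equation}\label{osc2}
\lim_{j\to\infty}\ \sup_{x\in\R,\ t\le1}\E\Big|\int_0^tQ\big(\beta(V_s),\xi_jV_s\big)B_j(V_s)\,\diff s\Big|=0.
\end{equation}

By (a), we have $|Q|\le1$. Since $Q(l,y)T_a(l+\varepsilon,y)=T_a(l+\varepsilon,y)-l-\varepsilon$, the Lipschitz bound in (a) yields
\[
\big|Q(l,y)T_a(l,y)-\big(T_a(l,y)-l\big)\big|\le5\varepsilon.
\]
As $\varepsilon$ is arbitrary, \eqref{osc2} implies that
\[
e_j:=\sup_{x\in\R,\ t\le1}\E\Big|\int_0^t\big(B_j(V_s)-\beta(V_s)\big)\diff s\Big|\longrightarrow0.
\]
Finally, $\E|V_t-U_t^{\beta,x}|\le e_j+\mathrm{Lip}(\beta)\int_0^t\E|V_s-U_s^{\beta,x}|\diff s$ for $t\le1$. Gronwall's inequality completes the proof.
\end{proof}

\subsection{Iteration}

Let $a$ be as in the proposition, and put $a_k:=\theta^ka$. Starting from $\beta_0:=0$ and $\beta_0^+:=a$, define
\[
\beta_{k+1}(u):=T_{a_k}\big(\beta_k(u),\xi_{j_k}u\big),\qquad \beta^+_{k+1}(u):=T_{a_k}\big(\beta^+_k(u),\xi_{j_k}u\big),\qquad k\ge0.
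\]
By Lemma \ref{lem_hom}, all these functions lie in $\mathcal B$, and we can choose $j_k$ so large that
\begin{equation}\label{step}
\E\big|U_1^{\beta_{k+1},x}-U_1^{\beta_k,x}\big|+\E\big|U_1^{\beta^+_{k+1},x}-U_1^{\beta^+_k,x}\big|\le2^{-k-2}a,\qquad x\in\R.
\end{equation}
By (d) and induction, $\beta_k^+=\beta_k\vee a_k$. By (b), we have $0\le\beta_k\le2a$ and $|\beta_{k+1}-\beta_k|\le2a_k$. Hence $\beta_k$ and $\beta_k^+$ converge uniformly to the same continuous function $b:\R\to[0,2a]$.

Fix $x$, and let $\Delta_k:=U_1^{\beta_k^+,x}-U_1^{\beta_k,x}$. Then $|\Delta_k|\le2a$ and $\Delta_0=a$, so \eqref{step} gives $\E\Delta_k\ge a/2$ for all $k$.

For a fixed path of $X$, the functions $U^{\beta_k,x}-X$ and $U^{\beta_k^+,x}-X$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem and the continuity of $b$, every subsequence of $U^{\beta_k,x}$ or $U^{\beta_k^+,x}$ has a further subsequence that converges uniformly on $[0,1]$ to a solution of \eqref{sde}. By \eqref{sandwich}, it follows that $\limsup_k\Delta_k\le\oU^x_1-\uU^x_1$. The reverse Fatou lemma now gives
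\[
\E\big[\oU^x_1-\uU^x_1\big]\ge\limsup_{k\to\infty}\E\Delta_k\ge\frac a2.
\]
This proves Proposition \ref{prop_counter}. \qed

\appendix
\section{Proof of Lemma \ref{lem_point}}\label{app}

(1) We may take $y=0$. Let $m$ be the occupation measure of $U$. Fix a smooth, compactly supported function $\chi$ that equals $1$ on $[-2,2]$, and put $f_\varepsilon(u):=\chi(u)\sqrt{\varepsilon^2+u^2}$ for $\varepsilon\in(0,1]$. The functions $f_\varepsilon$ and $f_\varepsilon'$ are bounded, and $f_\varepsilon''$ is bounded below, uniformly in $\varepsilon$. Together with \eqref{dynkin}, this gives a constant $C$, independent of $\varepsilon$, such that
\[
\cL f_\varepsilon\ge-C\ \text{ on }\R,\qquad \int\cL f_\varepsilon\,\diff m\le C,
\]
and
\[
\cL f_\varepsilon(0)\ge\frac{\sigma^2}{2\varepsilon}+\int_{\{|z|<1\}}\big(\sqrt{\varepsilon^2+z^2}-\varepsilon\big)\Pi(\diff z)-C.
\]
The first two bounds imply $m(\{0\})(\cL f_\varepsilon(0)+C)\le2C$. Since $X$ has unbounded variation, the third shows that $\cL f_\varepsilon(0)\to\infty$ as $\varepsilon\downarrow0$. Hence $m(\{0\})=0$.

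(2) A function of bounded variation that is the sum of its jumps has derivative zero almost everywhere. So a.s.\ $U'_t=\delta+a_t$ for almost every $t$. If $t\in N$ is not isolated in $N$ and $U$ is differentiable at $t$, then $U'_t=0$. As $N$ has only countably many isolated points, the claim follows. \qed

\begin{thebibliography}{99}
\small

\bibitem{Amb} L. Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.}, 158:227--260, 2004.

\bibitem{AP} O. V. Aryasova and A. Yu. Pilipenko. On differentiability with respect to the initial data of the solution to an SDE with a L\'evy noise and discontinuous coefficients. \emph{Stochastics}, 86:643--654, 2014.

\bibitem{ABM} S. Athreya, O. Butkovsky, and L. Mytnik. Strong existence and uniqueness for stable stochastic differential equations with distributional drift. \emph{Ann. Probab.}, 48:178--210, 2020.

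\bibitem{BF} C. Berg and G. Forst. \emph{Potential Theory on Locally Compact Abelian Groups}. Springer, 1975.

\bibitem{Ber} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.

\bibitem{Bin} P. Binding. The differential equation $\dot x=f\circ x$. \emph{J. Differential Equations}, 31:183--199, 1979.

\bibitem{CSZ} Z.-Q. Chen, R. Song, and X. Zhang. Stochastic flows for L\'evy processes with H\"older drifts. \emph{Rev. Mat. Iberoam.}, 34:1755--1788, 2018.

\bibitem{CZZ} Z.-Q. Chen, X. Zhang, and G. Zhao. Supercritical SDEs driven by multiplicative stable-like L\'evy processes. \emph{Trans. Amer. Math. Soc.}, 374:7621--7655, 2021.

\bibitem{CPRY} I. Czarna, J.-L. P\'erez, T. Rolski, and K. Yamazaki. Fluctuation theory for level-dependent L\'evy risk processes. \emph{Stochastic Process. Appl.}, 129:5406--5449, 2019.

\bibitem{Dav} A. M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, Art. ID rnm124, 2007.

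\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{Kul} A. M. Kulik. On weak uniqueness and distributional properties of a solution to an SDE with $\alpha$-stable noise. \emph{Stochastic Process. Appl.}, 129:473--506, 2019.

\bibitem{Kur} V. P. Kurenok. Stochastic equations with time-dependent drift driven by L\'evy processes. \emph{J. Theoret. Probab.}, 20:859--869, 2007.

\bibitem{KL} A. E. Kyprianou and R. L. Loeffen. Refracted L\'evy processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 46:24--44, 2010.

\bibitem{LG} J.-F. Le Gall. Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. In \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986, pages 15--31. Springer, 1983.

\bibitem{Nad} N. Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 24:537--549, 1997.

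\bibitem{Nob} K. Noba. On the optimality of the refraction--reflection strategies for L\'evy processes. \emph{Stochastic Process. Appl.}, 160:174--217, 2023.

\bibitem{NPY} K. Noba, J. L. P\'erez, and K. Yamazaki. Refraction strategies in stochastic control: optimality for a general L\'evy process model. arXiv preprint, 2023.

\bibitem{Pic} L. C. Piccinini. Homogeneization problems for ordinary differential equations. \emph{Rend. Circ. Mat. Palermo (2)}, 27:95--112, 1978.

\bibitem{Pri12} E. Priola. Pathwise uniqueness for singular SDEs driven by stable processes. \emph{Osaka J. Math.}, 49:421--447, 2012.

\bibitem{Pri18} E. Priola. Davie's type uniqueness for a class of SDEs with jumps. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 54:694--725, 2018.

\bibitem{Sat} K. Sato. \emph{L\'evy Processes and Infinitely Divisible Distributions}. Cambridge University Press, 1999.

\bibitem{Sie} D. Siegmund. The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes. \emph{Ann. Probab.}, 4:914--924, 1976.

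\bibitem{TTW} H. Tanaka, M. Tsuchiya, and S. Watanabe. Perturbation of drift-type for L\'evy processes. \emph{J. Math. Kyoto Univ.}, 14:73--92, 1974.

\bibitem{Zvo} A. K. Zvonkin. A transformation of the phase space of a diffusion process that removes the drift. \emph{Math. USSR-Sb.}, 22:129--149, 1974.

\end{thebibliography}

\end{document}
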